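\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\mathbf w}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The number of Zaremba numerators]{Expansion along Bounded Geodesics and the Number of Zaremba Numerators}
\author{Claude}
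\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured asymptotic formula for the number of fractions with denominator $q$ and partial quotients at most $M$, for all but $O(N^\epsilon)$ denominators $q\le N$, once $M\ge(\log\log q)^{1+o(1)}$. For fixed large $M$ we prove it with a power saving, and again with $O(N^\epsilon)$ exceptions, among the denominators having a divisor in a suitable range.
\end{abstract}
\maketitle

\section{Introduction}

A reduced fraction $a/q\in(0,1)$ has a unique continued fraction expansion $[a_1,\dots,a_n]$ with $a_n\ge2$. Let $R_M(q)$ be the number of numerators $a$ for which every $a_i$ is at most $M$. Let $w_M$ be the Hausdorff dimension of the set of reals with the same restriction, so that $1-w_M\sim 6/(\pi^2M)$ \cite{He92}.

Zaremba \cite{Za} conjectured that $R_M(q)>0$ for some absolute $M$ and all $q\geq 2$. Behind this stands a much finer prediction, which goes back to Hensley \cite{He96} and Bourgain--Kontorovich \cite{BK}.

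\begin{conj}[\cite{Co}; {\cite[Conjecture 1.3.2]{Ko}}]\label{conj}
For fixed $M\ge2$, as $q\to\infty$,
$$R_M(q)\sim c_M\,\varphi(q)\,q^{2w_M-2}.$$
\end{conj}

The constant $c_M$ is dictated by the average over $q$. Cesaratto and Vall\'ee \cite{CV} showed that, for some absolute $\gamma>0$ and uniformly for all sufficiently large $M$,
\begin{equation}\label{CV}
\sum_{q\le Y}R_M(q)=\frac{3c_M}{\pi^2w_M}Y^{2w_M}+O(Y^{2-\gamma}),\qquad c_M=1+O\Big(\frac{\log M}M\Big).
\end{equation}

We prove two theorems.

\begin{theorem}\label{A}
For every $\epsilon>0$ there are a constant $C$ and a set $\mathcal X\subset\mathbb N$ with $|\mathcal X\cap[1,N]|\ll N^\epsilon$ such that, as $q\to\infty$ outside $\mathcal X$,
$$R_M(q)\sim\varphi(q)\,q^{2w_M-2}\qquad\text{uniformly for } M\ge C\log\log q\,(\log\log\log q)^2 .$$
\end{theorem}

\begin{theorem}\label{B}
Let $0<\alpha<\beta\le\frac1{10}$. There are $M_0$ and $c>0$ such that for each $M\ge M_0$,
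$$R_M(q)=c_M\,\varphi(q)\,q^{2w_M-2}\big(1+O(q^{-c})\big)$$
for all but $O(N^{5\beta})$ of the integers $q\le N$ that have a divisor in $[q^\alpha,q^\beta]$.
\end{theorem}

Theorem \ref{A} applies to almost all members of any set with polynomial growth, such as the primes or the values of a polynomial. The integers in Theorem \ref{B} have lower density $1-O(\alpha/\beta)$, and include every $q$ with no prime factor above $q^{\beta-\alpha}$.

Bourgain and Kontorovich \cite{BK} proved $R_{50}(q)>0$ for almost all $q$, and Huang \cite{Hu} lowered $50$ to $5$. Their circle method gives lower bounds for $R_M(q)$ outside a set of size $O(N^{1-c})$ with $c$ small \cite{MOW}. Moshchevitin, Murphy and Shkredov \cite{MMS} brought expansion to bear on individual denominators. For a class of $q$ containing the large primes, Shkredov \cite{Sh} obtains $R_{100M}(q)\ge q^{2w_M-1-o(1)}$ for large fixed $M$, and $R_{M+2}(q)\ge q^{2w_M-1-o(1)}$ for $M\gg\sqrt{\log q}$. He asks for the true order of $R_M(q)$. Zhang \cite{Zh} supplied the expansion theory for all moduli and combined it with Shkredov's argument to deduce Zaremba's conjecture. None of these results is an asymptotic formula in the range of our theorems.

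The starting point of \cite{MMS,Sh,Zh} is that the first half of the continued fraction can be read from the position of $a/q$, and the second half from that of $\bar a/q$. Expansion in $\mathrm{SL}_2(\Z/q\Z)$ makes the halves independent, provided that a stretch in the middle is left unconstrained. An exact count must include the middle. We show that the condition there may be replaced by its conditional expectation given the two ends.

Suppose this fails for $N^\epsilon$ denominators. Their fractions are then the edges of a weighted graph with a large singular value. There are enough edges for the middle stretches met along a random path to behave like a random walk. The failure is also repeated under many symmetries $x\mapsto bx$ or $x\mapsto x+j/Q$, and we show that one graph cannot accommodate all of them.

Amplification by such symmetries follows Venkatesh \cite{Ve}; see also \cite{ELS}. Playing many pseudorandom weightings of a graph against its number of vertices is the idea behind lower bounds for two-query locally decodable codes \cite{KW}. The method of \S\ref{s4} is a cluster expansion, as in statistical mechanics.

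In \S\ref{s2} we pass to geodesics. In \S\ref{s3} we build the model and evaluate it by Zhang's counting theorem. The new estimates are Theorem \ref{exp} in \S\ref{s4} and Theorem \ref{count} in \S\ref{s5}. Theorems \ref{A} and \ref{B} are deduced in \S\ref{s6}. The critical denominator argument of \cite{Sh} is not used.

\begin{remark}
We do not prove Conjecture \ref{conj} in full. The method needs many denominators at once, so it says nothing about any prescribed $q$, and it needs $M$ large. For prime $q$ our only symmetries are multiplications by the divisors of one integer of size $q^{O(1)}$. The divisor bound is the source of the $\log\log q$ in Theorem \ref{A}.
\end{remark}

\section{Bounded geodesics}\label{s2}

Fix $0<\kappa\le10^{-3}$ and let $N$ be large. We work with integers $J\ge1$ and $m$ (even) and with parameters satisfying
\begin{equation}\label{par}
\begin{gathered}
L=\log N,\qquad r=2^{J+1}\le L,\qquad \ell=C_0J,\qquad T=\ell m\in[\kappa L,2\kappa L],\\
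M\ge C_0r\ell,\qquad \theta^{144m}\le\delta\le\theta^{2m}.
\end{gathered}
\end{equation}
Here $\theta$ is a small absolute constant and $C_0$ is a constant large in terms of $\theta$. In \S\S\ref{s2}--\ref{s5}, the letters $c,C$ denote positive absolute constants independent of $\theta$ and $C_0$. Thus powers of $L$ are negligible against $e^m$, and $\theta^{-Cm}$ is negligible against $e^{cT}$.

Let $G=\mathrm{PSL}_2(\R)$, $\Gamma=\mathrm{PSL}_2(\Z)$, $X=\Gamma\backslash G$ and $X_Q=\Gamma(Q^2)\backslash G$. The quotients carry their invariant probability measures. Let $B_\varepsilon\subset G$ be the ball about the identity for a left invariant metric, and put
$$n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n_x=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad g_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\quad \omega=\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
$$[v,u]=\frac1{\sqrt{1-uv}}\begin{pmatrix}1&u\\v&1\end{pmatrix}.$$
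The geodesic $t\mapsto zg_ti$ runs from $z\infty$ to $z0$. If $\gamma=\left(\begin{smallmatrix}a&*\\q&d\end{smallmatrix}\right)\in\Gamma$, $x=a/q$ and $y=-d/q$, then
\begin{equation}\label{flip}
n_xg_t=\gamma\, n_y\,g_{2\log q-t}\,\omega .
\end{equation}

\subsection{Coding}
Let $z\in G$, and consider a cusp that is not an endpoint of its geodesic. Move the cusp to $\infty$ by $\Gamma$, so that the geodesic runs from $x_-$ to $x_+$. Call the cusp \emph{bad} if there are at least $M+2$ integers between $x_-$ (excluded) and $x_+$ (included). The geodesic then enters the Ford disc $\{\operatorname{Im}>1\}$ of the cusp at a definite \emph{entry time}. Let $W_{[t_1,t_2)}(z)$ be $1$ if no bad cusp has entry time in $[t_1,t_2)$, and $0$ otherwise. This is a function on $X$.

Take $z=n_x$ with $x=[a_1,\dots,a_n]$. By Legendre's theorem a bad cusp is a convergent $p_{i-1}/q_{i-1}$. Up to sign and integer translation, this cusp has $x_-=-q_{i-2}/q_{i-1}$ and $x_+=[a_i;a_{i+1},\dots,a_n]$. So the number of integers is $a_i+1$ for $i\ge2$, and $a_1$ for $i=1$. Hence the fractions counted by $R_M$ have indicator function
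$$F(x)=\mathbf 1_{\{x\}>1/(M+1)}\,W_{(-\infty,\infty)}(n_x).$$
The two ends of this condition are
$$f^-_t(x)=\mathbf 1_{\{x\}>1/(M+1)}W_{(-\infty,0)}(n_xg_t),\qquad f^+_t(y)=W_{[0,\infty)}(n_yg_t\omega).$$
Both are nonincreasing in $t$.

Call $z\in X$ \emph{$(\tau,\varepsilon)$-unstable} if $W_{[0,\tau')}(zh)$ is not constant for $h\in B_\varepsilon$, $|\tau'-\tau|\le\varepsilon$.

\begin{lemma}\label{reg}
Let $\mathcal O\subset G$ be compact, $\tau\ge1$ and $\varepsilon\le\frac12$. Uniformly in $M\ge10$ and $z\in X$:
\begin{enumerate}
\item for $t\ge0$, the function $f^\pm_t$ has $O(e^t)$ jumps on $\R/\Z$;
\item $\vol\{h\in\mathcal O:W_{[0,\tau)}(zh)=0\}\ll\tau/M$;
\item $\vol\{h\in\mathcal O:zh\text{ is }(\tau,\varepsilon)\text{-unstable}\}\ll e^\tau\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only $O(e^t)$ Ford discs modulo $1$ reach height $e^{-t}$, and each removes $O(1)$ intervals.

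(2) Fix an integer $0\le j<\tau$, write $h=h'n_u$, and cut the range of $u$ into intervals of length $e^{-j}$. On each of them $zh'n_ug_j$ traces a horocycle arc of length $1$. Ford discs are disjoint, so $O(1)$ of them come within distance $1$ of this arc. If one is bad with entry time in $[j,j+1)$, the forward endpoint lies within visual angle $O(1/M)$ of its cusp. This happens on a proportion $O(1/M)$ of the arc. Now sum over $j$.

(3) Only $O(e^\tau)$ Ford discs are within reach. Move one of their cusps to $\infty$. If it is bad for $zh$ with nonnegative entry time, then $zhi$ has height at most $1$ and $|zhi-x_-|\le2$. So $\lfloor x_-\rfloor$ takes $O(1)$ values as $h$ varies. The set of $h$ for which this cusp is bad with entry time in $[0,\tau\pm\varepsilon)$ is therefore semialgebraic of bounded complexity. An unstable $zh$ has $h$ within $O(\varepsilon)$ of the boundary of one of these sets. Each such neighbourhood has volume $O(\varepsilon)$ \cite{Wo}.
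\end{proof}

We say \emph{$\varepsilon$-unstable} for $(\tau,O(\varepsilon))$-unstable with a prescribed $\tau\in[1,2]$. By (3), such points have measure $O(\varepsilon)$ in $X$. Consider two geodesic segments of length $O(T)$ that stay within $\varepsilon$ of each other, endpoints included. They have the same weight $W$ unless one of $O(T)$ prescribed points of the first is $\varepsilon$-unstable.

\subsection{Mixing}
For $\cG\subset G$ of finite volume, let $P_\cG\psi(z)$ be the mean of $\psi(zh)$ over $h\in\cG$. Let $\Pi$ be the projection to constants. Selberg's $\frac3{16}$ theorem and spectral transfer \cite[\S3.2 and Theorem 4.1]{GN} give, uniformly in $Q$,
\begin{equation}\label{gap}
\|P_\cG-\Pi\|_{L^2(X_Q)}\ll\vol(\cG)^{-c}.
\end{equation}
Let $K\geq 1$. Call $A:X\to[-1,1]$ \emph{$K$-past} if $\|A(\cdot\, h)-A\|_1\le K|u|$ for $h=n_u$ and $h=g_u$. Define \emph{$K$-future} likewise, with $\bar n_u$ and $g_u$. By Lemma \ref{reg}, for $t\ge1$ the function $W_{[-t,0)}$ is $O(t)$-past and $W_{[0,t)}$ is $O(t)$-future. Apply \eqref{gap} to $\{n_ug_{t+s}\bar n_v:|u|,|s|,|v|\le e^{-t/4}\}$, which has volume $\asymp e^{t/4}$. For $K$-past $A$ and $K$-future $B$ this gives
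\begin{equation}\label{mix}
\int_XA(z)B(zg_t)\,dz=\int_XA\int_XB+O(Ke^{-ct}).
\end{equation}
Long closed horocycles equidistribute at a polynomial rate \cite{Sa}. Applying this to a smooth majorant of the unstable set, we get
\begin{equation}\label{horo}
\operatorname{meas}\{x\in[0,1]:n_xg_t\text{ is $\varepsilon$-unstable}\}\ll\varepsilon+e^{-ct}.
\end{equation}

\section{A model for the middle}\label{s3}

Let $\chi$ be a smooth symmetric probability density on $B_\delta$, of size $O(\delta^{-3})$ and with Lipschitz constant $O(\delta^{-4})$. Let $\chi_z$ be the density on $X$ of $zh$ when $h$ has law $\chi$, so that $\chi_z(z')=\chi_{z'}(z)$. Put $S\psi(z)=\int\chi_z\psi$. The set $X^\delta$ where the injectivity radius exceeds $10\delta$ has measure $1-O(\delta)$. Near it, $\chi_z$ obeys the same bounds as $\chi$. Define
\begin{align*}
W^\circ(z)&=(1+\delta)^{-1}W_{[0,2T)}(z)\,\mathbf 1\{z,\,zg_{2T}\in X^\delta\},\\
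W^\flat(z)&=\int_XW^\circ(z')\,\chi_{z'}(z)\,\chi_{z'g_{2T}}(zg_{2T})\,dz',\qquad \Delta=W_{[0,2T)}-W^\flat .
\end{align*}
By \eqref{mix} we have $0\le W^\flat\le1$. If $z$ and $zg_{2T}$ each move by at most $\varepsilon$, then $W^\flat$ changes by $O(\delta^{-7}\varepsilon)$.

\begin{lemma}\label{center}
If $A$ is $K$-past, $B$ is $K$-future and $K\ge T$, then $\int_XA(z)\Delta(z)B(zg_{2T})\,dz\ll K\delta$.
\end{lemma}

\begin{proof}
Apply \eqref{mix} to $A\chi_{z'}$ and $B\chi_{z'g_{2T}}$. This gives
$$\int A(z)W^\flat(z)B(zg_{2T})\,dz=\int SA(z)\,W_{[0,2T)}(z)\,SB(zg_{2T})\,dz+O(K\delta).$$
Now $SA(z)$ is an average of $A(z\bar n_vg_sn_u)$ with $u,s,v\ll\delta$. We may drop $g_sn_u$ at a cost $O(K\delta)$. The substitution $z\mapsto z\bar n_{-v}$ then removes $\bar n_v$, and changes the other two factors by $O(T\delta)$ in $L^1$. So $SA$ may be replaced by $A$. Reversing time, $SB$ may be replaced by $B$.
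\end{proof}

For $t_-\le t_0-T-1$ and $t_+\ge t_0+T+1$ put
$$\Phi(z;t_-,t_0,t_+)=W_{[t_-,t_0-T)}(z)\,\Delta(zg_{t_0-T})\,W_{[t_0+T,t_+)}(z).$$
We call this function of $z$ a \emph{window} if $|t_\pm|\le6T$. Lemma \ref{center} shows that
\begin{equation}\label{meanzero}
\int_X\phi\ll T\delta\qquad\text{for every window }\phi .
\end{equation}
For rational $x$ set
$$\Psi_t(x)=\mathbf 1_{\{x\}>1/(M+1)}\Phi(n_xg_L;-\infty,t,\infty),\qquad\Psi=\int_0^1\Psi_t\,dt .$$
Our model for $F$ is $F-\Psi$. Below, $\E_a$ is the mean over reduced residues modulo $q$.

\begin{proposition}\label{model}
There is a function $\rho_\delta$ on $[N,2N]$, with Lipschitz constant $O(\delta^{-7}/N)$, such that for every integer $q$ in this range
$$\frac{R_M(q)}{\varphi(q)}=\rho_\delta(q)+\E_a\Psi(a/q)+O(e^{-cT}).$$
\end{proposition}

\begin{proof}
Let $H=\lfloor e^{T/3}\rfloor$, and let $A,B\subset\Z/q\Z$ be disjoint unions of translates of $[1,H]$. By \cite[Theorem 3.1]{Zh}, whose proof uses only this form of the sets, the number of $(j,a,d)\in[1,H]\times A\times B$ with $(a+2j)(d+2j)\equiv1 \pmod q$ is
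$$\frac{\varphi(q)}{q^2}|A||B|H+O\big(q^{o(1)}\sqrt{|A||B|}\,H^{1-c}\big).$$
Suppose $f_1,f_2:\R/\Z\to[0,1]$ have variation at most $q/H^2$. Making them constant on blocks of $H$ residues, and shifting them by $2j\le2H$ residues, changes them by $O(q/H)$ in $\ell^1(\Z/q\Z)$. Decomposing into level sets, we find
\begin{equation}\label{indep}
\E_af_1(a/q)f_2(-\bar a/q)=\int f_1\int f_2+O(q^{o(1)}H^{-c}).
\end{equation}

Put $t_1=L-T+t$ and $t_2=2\log q-L-T-t$. By \eqref{flip}, with $x=a/q$ and $y=-\bar a/q$,
$$(F-\Psi)(x)=\int_0^1\!\int_XW^\circ(z')\cdot f^-_{t_1}(x)\chi_{z'}(n_xg_{t_1})\cdot f^+_{t_2}(y)\chi_{z'g_{2T}}(n_yg_{t_2}\omega)\,dz'\,dt .$$
The functions of $x$ and of $y$ here have size $O(\delta^{-3})$ and variation $O(\delta^{-4}Ne^{-T})$. So \eqref{indep} applies, and we let $\rho_\delta(q)$ be the integral of the right side over $(x,y)\in[0,1]^2$. It depends on $q$ only through $t_2$. The Lipschitz bound follows from that for $\chi$, together with the monotonicity of $f^+_{t_2}$ in $t_2$ and the integration over $t$.
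\end{proof}

Next we check that the model is correct on average over all $q$ in a short interval.

\begin{proposition}\label{average}
Let $\varepsilon=\delta^{1/9}$ and $\cI=[N,(1+\varepsilon)N]$. Then $\sum_{q\in\cI}\varphi(q)\,\E_a\Psi(a/q)\ll\varepsilon^2N^2$.
\end{proposition}

\begin{proof}
Fix $t\in[0,1]$. Define two functions on $G$ by
\begin{align*}
\tilde A(n_x\bar n_vg_{L-T+s})&=f^-_{L-T+s}(x)&&\text{if }|v|\le\varepsilon^2,\ |s-t|\le\varepsilon^2,\\
\tilde B(n_y\bar n_{v'}g_{L-T+s'}\omega)&=f^+_{L-T+s'}(y)&&\text{if }|v'|\le\varepsilon^2,\ 0\le s'+t\le2\log(1+\varepsilon),
\end{align*}
and by zero elsewhere. Let $A,B$ be their sums over $\Gamma_\infty\backslash\Gamma$. These are bounded. By Lemma \ref{reg}(1) and monotonicity they are, up to constant factors, $O(1)$-past and $O(1)$-future. Unfolding the integral in Lemma \ref{center} gives
$$\sum_{a/q\bmod 1}\int_G\tilde A(z)\Delta(z)\tilde B(\gamma^{-1}zg_{2T})\,dz\ll T\delta,$$
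with $\gamma$ as in \eqref{flip}. By \eqref{flip}, the two sets of coordinates of $z$ are related by
$$n_{x-a/q}\,\bar n_v\,g_s=\bar n_{-q^2(y+d/q)}\,n_{-v'/q^2}\,g_{2\log(q/N)-s'} .$$
So $x-a/q$, $y+d/q$ and $s+s'-2\log(q/N)$ are all $O(q^{-2})$. Haar measure is a constant multiple of $dx\,dv\,ds=q^{-2}(1+O(q^{-2}))\,dv'\,dv\,ds$. Apart from $O(\varepsilon^2N^2)$ fractions with $q$ near an end of $\cI$, the condition on $s'$ just says that $q\in\cI$.

We may replace the integrand by $\Psi_s(a/q)$, with a total error equivalent to that of $O(N^{2-c})$ fractions. Indeed, the fractions are $\gg N^{-2}$ apart. So for $f^\pm$ this follows from Lemma \ref{reg}(1) and monotonicity. For $\Delta$ it follows from \eqref{horo}, because the middle segment moves by $O(e^T/N)$. We conclude that
$$\sum_{q\in\cI}\varphi(q)\,\E_a\frac1{2\varepsilon^2}\int_{|s-t|\le\varepsilon^2}\Psi_s(a/q)\,ds\ll N^2(\varepsilon^{-6}T\delta+\varepsilon^2)\ll\varepsilon^2N^2 .$$
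Now integrate over $t\in[0,1]$.
\end{proof}

\section{Expansion along bounded geodesics}\label{s4}

It remains to bound $\E_a\Psi(a/q)$. We first say what we need from our symmetries.

Let $\mathcal S=\{1,\dots,D\}^{J+1}$, with coordinates numbered $0,\dots,J$. A \emph{$0$-tree} is a pair of points of $\mathcal S$, possibly equal, that agree in the coordinates above $0$. An \emph{$i$-tree} is a pair of $(i-1)$-trees that agree in the coordinates above $i$ and differ in coordinate $i$. A \emph{tree} is a $J$-tree, listed as an $r$-tuple $(s^1,\dots,s^r)$. It is \emph{degenerate} if each of its $0$-trees consists of two equal points.

\begin{definition}\label{system}
Let $Q\le N^{1/5}$, $D\ge L$ and $D^{2^J}\ge N^{20}$. A \emph{system of level $Q$} is a family of maps $\lambda_s\in G$, $s\in\mathcal S$, with two properties.
\begin{enumerate}
\item Each $\lambda_s$ is either $x\mapsto bx$ with $b\mid Q$ and $b\le e^T$, or $x\mapsto x+j/Q$ with $j\in\Z$. We put $t_s=\log b$ or $t_s=0$ accordingly.
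\item For every nondegenerate tree and all windows $\phi_1,\dots,\phi_r$,
$$\Big|\int_{X_Q}\prod_{i=1}^r\phi_i(\lambda_{s^i}z)\,dz\Big|\le\theta^m .$$
\end{enumerate}
\end{definition}

The integral makes sense because $\lambda_s\Gamma(Q^2)\lambda_s^{-1}\subset\Gamma$. Our goal in this section is to turn this bound on a mean into a bound on an operator norm. Fix a system and a nondegenerate tree.

\subsection{Chains}
Let $\cG=\{n_ug_{\ell+t}\bar n_v:|u|,|v|\le\frac14,\ |t|\le1\}$ and $P=P_\cG$. Then $\vol\cG\asymp e^\ell$, so $\|P-\Pi\|\le e^{-c\ell}\le\theta$.

A \emph{chain} consists of a uniform point $\zeta_0\in X_Q$, uniform \emph{steps} $h_1,\dots,h_{10m}\in\cG$, and uniform triples $(v_j^*,u_j^*,o_j)\in[-\frac12,\frac12]^2\times[-2,2]$ for $0\le j\le10m$, all independent. Its \emph{nodes} are $\zeta_j=\zeta_{j-1}h_j$. Each node is uniform and independent of the steps and triples.

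An interval $[p,p']$ of nodes is called a \emph{piece}. It determines numbers $v_j,u_j$ by
$$v_p=v_p^*,\qquad u_{p'}=u^*_{p'},\qquad u_{j-1}=h_j(u_j),\qquad 1/v_{j-1}=h_j(1/v_j).$$
The maps $u_j\mapsto u_{j-1}$ and $v_{j-1}\mapsto v_j$ send $[-\frac12,\frac12]$ into itself and contract by $O(e^{-\ell})$. The points $\hat\zeta_j=\zeta_j[v_j,u_j]g_{o_j}$ lie on one geodesic, with $\hat\zeta_j=\hat\zeta_{j-1}g_{\tau_j}$ and $\tau_j=\ell+O(1)$. Give step $j$ of the piece the weight
$$\w_j=\prod_{i=1}^rW_{[0,\tau_j)}(\lambda_{s^i}\hat\zeta_{j-1}).$$
A piece inside $[0,2m]$ or $[8m,10m]$ has weight $\prod_j\w_j$. For a piece containing $[2m,8m]$, write $\hat\zeta_p=\hat\zeta_{5m}g_{t_-}$ and $\hat\zeta_{p'}=\hat\zeta_{5m}g_{t_+}$, and take the weight
\begin{equation}\label{weight}
\prod_{i=1}^r\Phi(\lambda_{s^i}\hat\zeta_{5m};t_-,t_{s^i},t_+)=\mathbf c\prod_{p<j\le2m}\w_j\prod_{8m<j\le p'}\w_j .
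\end{equation}
Here $\mathbf c$ is the same product of windows, taken from $\hat\zeta_{2m}$ to $\hat\zeta_{8m}$.

Any function $\w$ of the data in $[p,p']$ defines an operator $\psi\mapsto\E[\w\,\psi(\zeta_{p'})\mid\zeta_p=\cdot\,]$ on $L^2(X_Q)$. Its norm can only increase if $\w$ is replaced by a majorant of $|\w|$. Let $\cW_{p,p'}$ be the operator of \eqref{weight}.

\begin{theorem}\label{exp}
We have $\|\cW_{0,10m}\|\le(5\theta)^m$.
\end{theorem}

\subsection{Cutting a chain}
Let $p\le m$ and $p'\ge9m$. Deleting a set $\cC$ of steps in $(p,m]$ breaks $[p,p']$ into pieces. Let $\w^\cC$ be the product of their weights. Grouping the nonempty sets by their largest element gives
$$\w^\emptyset=\sum_{\cC\subset(p,m]}(-1)^{|\cC|}\w^\cC+\sum_{p<j\le m}\ \sum_{\cC\subset(p,j)}(-1)^{|\cC|}\w^{\cC\cup\{j\}} .$$
In terms of operators,
\begin{equation}\label{renew}
\cW_{p,p'}=\cR'_p+\sum_{p<j\le m}\cR_{j-p-1}\,P\,\cW_{j,p'} .
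\end{equation}
Here $\cR'_p$ is the operator of the first alternating sum, and $\cR_k$ is that of the alternating sum over all ways to cut a piece of $k$ steps inside $[0,m]$.

\begin{lemma}\label{polymer}
We have $\|\cR_k\|\le\theta^k$ and $\|\cR'_p\|\le2\theta^{m-p}$.
\end{lemma}

\begin{proof}
We first make $\mathbf c$ independent of the cuts. Let $\mathbf c_0$ be its value for the piece $[3m/2,17m/2]$. Enlarging this piece moves the geodesic segment between nodes $2m$ and $8m$ by $O(e^{-T/4})$. So $\mathbf c-\mathbf c_0\ll r\delta^{-7}e^{-T/4}$ outside an event of probability $O(rTe^{-T/4})$ that is determined by the smaller piece. The operator of this event on $[p,p']$ begins with $P^{m/2}$, so its norm is
$$\ll(rTe^{-T/4})^{1/2}+\|P-\Pi\|^{m/2}\ll e^{-cT}.$$
Replacing $\mathbf c$ by $\mathbf c_0$ therefore changes $\cR_p'$ by $O(2^me^{-cT})\le\theta^m$.

For $k\ge10$, let $E_{j,k}$ be the following event. For some piece that contains step $j$ and lies both in $[j-k-1,j+k]$ and in the piece being cut, either one of the points $\lambda_{s^i}\hat\zeta_{j-1}$ is $(\tau_j,e^{-k\ell/2})$-unstable, or $k=10$ and $\w_j=0$. For each such piece, $(v_{j-1},u_{j-1},o_{j-1},\tau_j)$ has bounded density given $\zeta_{j-1}$. By Lemma \ref{reg} and \eqref{par},
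$$\mathbb P(E_{j,k}\mid\zeta_{j-1})\le Crk^2\big(e^{\ell-k\ell/2}+\mathbf 1_{k=10}\,\ell/M\big)\le\theta^{400k}.$$
Nodes on opposite sides of $\zeta_{j-1}$ are independent given $\zeta_{j-1}$. So by Cauchy--Schwarz the operator of $\mathbf 1_{E_{j,k}}$ has norm at most $\theta^{200k}$.

Put $U_{j,k}=[j-k-1,j+k+1]$. Suppose that adding a cut at step $j'$ changes the factor $\w_j$. We claim that $E_{j,k}$ holds for some $k$ with $j'\in U_{j,k}$. If $|j'-j|=k+1\ge11$, the old and new pieces containing step $j$ have the same intersection with $[j-k-1,j+k]$. By contraction, both give data within $e^{-k\ell/2}$ of those given by this intersection, and $E_{j,k}$ follows. If $|j'-j|\le10$, one of the two values of $\w_j$ is $0$. Truncating the corresponding piece in the same way gives $E_{j,10}$.

Now consider either alternating sum, and let $n\ge1$ be the number of steps that may be cut. The sum is at most $2^n$ in absolute value. By the claim, it vanishes unless these $n$ steps are covered by intervals $U_{j,k}$ whose events hold. By Vitali's lemma, such a cover contains a disjoint subfamily with $\sum k\ge n/9$. For a disjoint family the operator of the joint event factors. Its norm is therefore at most $\prod\theta^{200k}\le\theta^{10n}\prod\theta^{100k}$. Summing over families gives the bound
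$$2^n\theta^{10n}\exp\Big(\sum_{k\ge10}(n+3k)\theta^{100k}\Big)\le\theta^n .$$
The case $n=0$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
Fix $p'$, and put $x_p=\|\cW_{p,p'}\|$ and $\bar x=\max_{p\le m}\|\Pi\cW_{p,p'}\|$. By \eqref{renew} and Lemma \ref{polymer},
$$x_p\le2\theta^{m-p}+2\bar x+\sum_{p<j\le m}\theta^{j-p}x_j .$$
Downward induction gives $x_p\le4(4\theta)^{m-p}+4\bar x$. The same argument at the right end, applied to $\Pi\cW_{p,p'}$, then gives
$$\|\cW_{0,10m}\|\le20(4\theta)^m+16\max_{p\le m,\ p'\ge9m}\|\Pi\cW_{p,p'}\Pi\| .$$
The last norm is the absolute value of the expectation of \eqref{weight}. Given the steps and triples, $\hat\zeta_{5m}$ is uniform in $X_Q$. So this norm is at most $\theta^m$ by Definition \ref{system}.
\end{proof}

\section{Counting paths}\label{s5}

Put $\varepsilon=e^{-m}$ and $\sigma=4\exp(-c_1m/r)$, where $c_1$ is a small absolute constant.

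\begin{theorem}\label{count}
Let $(\lambda_s)$ be a system of level $Q$, and let $\gcd(a_0,q_0,Q)=1$. Let $\cE\subset[N,(1+\varepsilon)N]$ be a set of at least $Q^2e^{7T}$ integers, all congruent to $q_0$ modulo $Q^2$. Choose $q\in\cE$ uniformly, and then choose $a$ modulo $qQ^2$ uniformly subject to $(a,q)=1$ and $a\equiv a_0\pmod{Q^2}$. Then
$$\E_{s\in\mathcal S}\big|\E_{q,a}\Psi(\lambda_s(a/q))\big|\le\sigma .$$
\end{theorem}

We suppose that the left side exceeds $\sigma$ and derive a contradiction.

\subsection{The graph}
Fix $\gamma_0\in\mathrm{SL}_2(\Z)$ with first column $(a_0,q_0)$ modulo $Q^2$. Each pair $(a,q)$ extends to a matrix $\gamma\equiv\gamma_0\pmod{Q^2}$, whose lower right entry $d$ is determined modulo $qQ^2$. By symmetry, $d$ is also uniform among the residues coprime to $q$ in a fixed class modulo $Q^2$. We regard $x=a/q$ and $y=-d/q$ as random points of $\R/Q^2\Z$.

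The size of $\cE$ is used only in the following estimate. For fixed $q$, M\"obius inversion shows that the $k$-th Fourier coefficient of $x$ is $\ll N^{o(1)}(k,q)/q$. Also $\E_{q,q'\in\cE}(q,q')\ll N^{1+o(1)}/|\cE|$. Hence for all $K\ge1$,
$$\sum_{0<|k|\le K}\big|\E\, e^{2\pi ikx/Q^2}\big|^2\ll N^{o(1)-2}\,K\,\E_{q,q'}(q,q')\ll\frac{N^{o(1)}K}{N|\cE|}.$$
The same holds for $y$. Let $U,V$ be independent and uniform in $[0,\varepsilon e^{-5T}/N]$. By Parseval, the densities of $x+U$ and $y+V$ with respect to normalized Lebesgue measure are within $e^{-T/2}$ of $1$ in $L^2$. We discard the outcomes at which either density exceeds $2$. They have probability $O(e^{-T})$.

Choose also $t\in[0,1]$ and $t_\pm\in\pm5T+[-\varepsilon,\varepsilon]$, uniformly and independently. Call $\mathsf e=(q,a,U,V,t_-,t,t_+)$ an \emph{edge}, and let $\nu$ be its law restricted to the outcomes we kept. Put
$$z(\mathsf e)=n_xg_L[-q^2V/N,\,NU],\qquad \phi_s(\mathsf e)=\Phi(\lambda_sz(\mathsf e);t_-,t_s+t,t_+).$$
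The geodesic of $z(\mathsf e)$ runs from $\gamma(y+V)=x-1/(q^2V)$ to $x+U$. Cut $\R/Q^2\Z$ into $n_0=\lceil Q^2Ne^{-5T}/\varepsilon\rceil\le N^2$ equal arcs. The \emph{left vertex} $I$ of $\mathsf e$ is the arc containing $x+U$. Its \emph{right vertex} $I'$ is the arc containing $y+V$.

Since $\lambda_sn_xg_L=n_{\lambda_sx}g_{L-t_s}$, identity \eqref{flip} gives
\begin{align*}
\Psi_t(\lambda_sx)=f^-_{L-5T-t_s}(\lambda_sx)&\cdot\Phi\big(\lambda_sn_xg_L;-5T,\,t_s+t,\,5T+2\log(q/N)\big)\\
&\cdot W_{[0,\infty)}(\lambda_s\gamma_0n_yg_{L-5T}\omega).
\end{align*}
We have $\lambda_s\gamma_0\in\Gamma\lambda'$ for an affine map $\lambda'$ with slope in $[Q^{-2},Q^2]$. By Lemma \ref{reg}(1), the first and third factors therefore have $O(\varepsilon n_0)$ jumps on $\R/Q^2\Z$. So, outside probability $O(\varepsilon)$, they equal $\{0,1\}$-valued functions $f_s(I)$ and $f'_s(I')$ of the vertices.

The geodesics of $n_xg_L$ and $z(\mathsf e)$ stay within $O(\varepsilon)$ of each other at times in $[-5T-1,5T+1]$, and within $e^{-2T}$ on the segment where $\Delta$ is evaluated. By \eqref{horo}, the second factor may be replaced by $\phi_s(\mathsf e)$ with mean error $O(T\varepsilon)$.

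Let $\mathcal T_s(I,I')$ be $n_0$ times the integral of $\phi_s\,d\nu$ over the edges joining $I$ to $I'$. With normalized counting measure on the arcs, we have shown that $\E_s|\langle f_s,\mathcal T_sf_s'\rangle|\ge\sigma/2$. By Cauchy--Schwarz and Jensen, for every $k\ge1$,
\begin{equation}\label{paths}
(\sigma/2)^{2k}\le\E_s\langle f_s,(\mathcal T_s\mathcal T_s^*)^kf_s\rangle=\int\E_s\,\xi(s)\,d\mu,\qquad\xi(s)=f_s(I_0)f_s(I_{2k})\prod_{i=1}^{2k}\phi_s(\mathsf e_i).
\end{equation}
Here $\mu$ is a measure on paths $\mathsf e_1,\dots,\mathsf e_{2k}$ from $I_0$ to $I_{2k}$. The vertex $I_0$ is uniform, and each edge is drawn from $n_0\nu$ restricted to the edges at the current vertex. The total mass of $\mu$ is at most $2^{2k}$.

\subsection{Paths are dominated by chains}
Join $2k$ chains end to end, traversing them alternately forwards and backwards, with independent steps and triples. For a single $s$, the weight of a chain means the corresponding factor in \eqref{weight} for the piece $[0,10m]$.

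\begin{lemma}\label{dom}
Fix $I_0$. Using auxiliary randomness, one can attach such a sequence of chains to each path, so that the $i$-th chain has weight $\phi_s(\mathsf e_i)$ for every $s$. The initial node has a density of $L^2(X_Q)$-norm at most $N^2$. Given this node, the measure induced on steps and triples is at most $\Lambda^{2k}$ times the uniform one, where $\Lambda=C^m$.
\end{lemma}

\begin{proof}
Represent a left vertex by $n_{x_I}g_{L-5T}\in X_Q$ and a right vertex by $\gamma_0n_{y_{I'}}g_{L-5T}\omega$, where $x_I,y_{I'}$ are the initial points of the arcs. For an edge joining them, these two points are within $O(\varepsilon)$ of $z(\mathsf e)g_{-5T}$ and $z(\mathsf e)g_{5T}$ respectively. At each visit to a vertex, choose a node by multiplying its representative by a fresh uniform element of a small fixed ball $B_c$. The initial node has density $O(Q^6N)$, which gives the $L^2$ bound.

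Consider an edge traversed from left to right, and condition on everything chosen before it. Write
$$\zeta_j=z(\mathsf e)\,g_{j\ell-5T}\,\mathsf b_j^{-1},\qquad \mathsf b_j=[v_j,u_j]g_{e_j}\qquad(0\le j\le10m),$$
where $\zeta_0,\zeta_{10m}$ are the nodes at the two vertices and the other $\mathsf b_j$ are chosen uniformly in $B_c$. If $c$ is small, the steps $h_j=\mathsf b_{j-1}g_\ell\mathsf b_j^{-1}$ lie in $\cG$. Put
$$v_0^*=v_0,\quad u^*_{10m}=u_{10m},\quad o_0=e_0+t_-+5T,\quad o_{5m}=e_{5m}+t,\quad o_{10m}=e_{10m}+t_+-5T,$$
and choose the remaining entries of the triples uniformly. Then $\hat\zeta_0,\hat\zeta_{5m},\hat\zeta_{10m}$ are the points of $z(\mathsf e)$ at times $t_-,t,t_+$. So the weights agree.

The pair $(v_0,u_0)$ has density $O(\varepsilon^{-2})$. Indeed, $x+U$ has density at most $2/|I|$ on $I$, and $V$ is independent of it. Seen from $\zeta_0$, these two variables move $u_0$ and $v_0$ across intervals of length $\asymp\varepsilon$, with bounded distortion. Given $z(\mathsf e)$, the steps have density at most $C^m$ with respect to Haar measure. Given the steps too, $(o_0,o_{5m},o_{10m})$ has density $O(\varepsilon^{-2})$.

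Finally, change variables from $u_0$ to $u_{10m}$. We have $u_0=h_1\cdots h_{10m}(u_{10m})$ and $h_1\cdots h_{10m}=\mathsf b_0g_{10T}\mathsf b_{10m}^{-1}$, so the Jacobian is $O(e^{-10T})$. Since $\vol(\cG)^{10m}\le C^me^{10T}$ and $\varepsilon=e^{-m}$, the density relative to the uniform law is at most $C^m$. Edges traversed from right to left are symmetric, with $(x,U)$ and $(y,V)$ interchanged.
\end{proof}

\subsection{Amplification}
For $\xi:\mathcal S\to[-1,1]$ define $\cA_0(s_1,\dots,s_J)=(\E_{s_0}\xi(s_0,\dots,s_J))^2$ and
$$\cA_i(s_{i+1},\dots,s_J)=D^{-2}\sum_{s_i\ne s_i'}\cA_{i-1}(s_i,s_{i+1},\dots)\,\cA_{i-1}(s_i',s_{i+1},\dots).$$
Write $\cA(\xi)=\cA_J\ge0$ and $Z=D^{2^J}$. Then $\cA(\xi)$ is a combination of the products $\xi(s^1)\cdots\xi(s^r)$ over trees. The coefficients are nonnegative with sum at most $1$, and those of the degenerate trees have sum at most $1/Z$. We claim that
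\begin{equation}\label{amp}
\cA(\xi)\ge\big((\E_s\xi)^2-J/D\big)_+^{2^J}.
\end{equation}
To see this, take numbers $x_1,\dots,x_D\in[0,1]$, and let $x'$ be the same list with its largest entry replaced by $0$. For $n\ge1$,
$$D^{-2}\sum_{j\ne j'}x_j^nx_{j'}^n\ge\big(\E_j(x_j')^n\big)^2\ge(\E_jx_j-1/D)_+^{2n}.$$
By induction $\cA_i\ge(\E_{s_1,\dots,s_i}\cA_0-i/D)_+^{2^i}$, and \eqref{amp} follows.

We now fix $\theta$ so that $(5\theta)^m\le\Lambda^{-10}$. Let $k$ be the least integer with $\Lambda^{20k}\ge Z$. Then $k\ll r\log D/m$, so $(\sigma/4)^{4k}\ge D^{-1/4}$ if $c_1$ is small. The right side of \eqref{amp} is a convex function of $\E_s\xi$ that vanishes at $0$. By \eqref{paths} and Jensen's inequality for $\mu/2^{2k}$,
\begin{equation}\label{lower}
\int\cA(\xi)\,d\mu\ge(D^{-1/4}-J/D)^{2^J}\ge Z^{-1/2}.
\end{equation}

For an upper bound, fix $I_0$ and $I_{2k}$. As $\cA\ge0$, Lemma \ref{dom} lets us replace paths by uniform chains at the cost of a factor $\Lambda^{2k}$. Now expand $\cA$. A nondegenerate tree contributes at most the absolute value of $(\cW\cW^*)^k1$ integrated against the law of the initial node, where $\cW=\cW_{0,10m}$. By Theorem \ref{exp} this is at most $N^2\Lambda^{-20k}\le N^2/Z$. We sum over $I_{2k}$, average over $I_0$, and use $\Lambda^{2k}\le NZ^{1/10}$ and $Z\ge N^{20}$. This gives
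$$\int\cA(\xi)\,d\mu\le n_0\Lambda^{2k}\,\frac{1+N^2}Z\le2N^5Z^{-9/10}\le2Z^{-13/20},$$
which contradicts \eqref{lower}. Theorem \ref{count} is proved.\qed

\section{Proof of the main theorems}\label{s6}

In each case below we choose $\kappa$ and $J$, and take for $m$ the least even integer with $\ell m\ge\kappa L$. Call $q\in[N,(1+e^{-m})N]$ \emph{exceptional} if $|\E_a\Psi(a/q)|>L\sigma$.

\subsection{Multiplicative Case}
For Theorem \ref{A}, let $\kappa=\min(\epsilon/30,10^{-3})$, $L_2=\log L$ and $L_3=\log L_2$. Let $J$ be the least positive integer with $2^J\ge4000JL_2/\kappa$. With constants depending on $\kappa$,
$$J\asymp L_3,\qquad r\ell\asymp L_2L_3^2,\qquad m/r\asymp L/(L_2L_3^2).$$
So \eqref{par} holds for $M\ge CL_2L_3^2$.

Take $J+1$ disjoint sets of $n=\lfloor T/(3(J+1)L_2)\rfloor$ primes in $(L^2,2L^2]$. Let $Q_0,\dots,Q_J$ be their products, and let $Q=\prod Q_i\le e^T$. Put $D=\lfloor2^{n/10}\rfloor$, so that $D^{2^J}\ge N^{20}$. By the Gilbert--Varshamov bound, $Q_i$ has divisors $b_i(1),\dots,b_i(D)$ any two of which differ in at least $n/4$ primes. Let $\lambda_s$ be multiplication by $\prod_ib_i(s_i)$.

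We check Definition \ref{system}(2). Consider an $i$-tree inside the given tree whose two halves use distinct divisors $b,b'$ of $Q_i$. The mean of its product of windows has the form $\langle\mathcal H\psi_1,\psi_2\rangle$. Here $\psi_1,\psi_2$ are functions on $\Gamma_0(Q_0\cdots Q_{i-1})\backslash G$, bounded by $1$, whose means are those of the two halves. The operator $\mathcal H$ is the Hecke operator, normalized to fix constants, of index
$$bb'/(b,b')^2\ge L^{n/2}\ge e^{C_0m/20}.$$
This index is squarefree and coprime to the level. By the bounds towards the Ramanujan conjecture \cite{KS}, $\|\mathcal H-\Pi\|$ is at most the index to the power $-\frac14$. Apply this to a $0$-tree with two distinct points, and then to each larger subtree containing it. By \eqref{meanzero}, the mean for the whole tree is $O(T\delta+Je^{-C_0m/80})\le\theta^m$.

If $(q,Q)=1$, then $\lambda_s$ permutes the reduced fractions modulo $1$ with denominator $q$. Sort the exceptional $q$ coprime to $Q$ by their class modulo $Q^2$ and by the sign of $\E_a\Psi(a/q)$. Theorem \ref{count}, averaged over $a_0$, shows that each class has fewer than $Q^2e^{7T}$ members.

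There are enough primes for $L$ pairwise coprime choices of $Q$. Each $q\le2N$ is coprime to at least one of them. So there are at most $e^{12T}$ exceptional $q$.

\subsection{Additive Case}
For Theorem \ref{B}, fix $J=J(\alpha)$ so that $D=\lfloor N^{\alpha/(2J+2)}\rfloor$ satisfies $D^{2^J}\ge N^{20}$. For $N^\alpha\le Q\le(2N)^\beta$ and $j_0\in\Z$, let
$$\lambda_s(x)=x+\frac1Q\Big(j_0+\sum_{i=0}^J(s_i-1)D^i\Big).$$
The difference of two distinct shifts has denominator at least $N^{\alpha/2}$.

We use the theorem of Bj\"orklund, Einsiedler and Gorodnik on multiple mixing for adele groups \cite[Theorem 1.6]{BEG}, in the case of $\mathrm{SL}_2$ over $\mathbb Q$. It provides $c'>0$ and a Sobolev norm $\|\cdot\|_*$, depending on $r$, with the following property. For at most $r$ functions $\psi_i\in C_c^\infty(X)$, and rationals $x_i$ whose differences have denominators at least $Y$, the mean of $\prod\psi_i(n_{x_i}z)$ is
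$$\prod\int_X\psi_i+O_r\Big(Y^{-c'}\prod\|\psi_i\|_*\Big).$$
Smooth each window at scale $e^{-7T}$ and cut it off at height $e^T$ in the cusp. This changes it by $O(e^{-T/2})$ in $L^1$ and leaves a Sobolev norm $e^{O_r(T)}$. In a nondegenerate tree some point occurs only once. Multiply together the windows at repeated points, and use \eqref{meanzero} at the unrepeated one. The mean in Definition \ref{system}(2) is then
$$\ll_r T\delta+e^{-T/2}+N^{-c'\alpha/2}e^{O_r(T)}.$$
This is at most $\theta^m$ if $\kappa\le\beta/100$ is small enough in terms of $\alpha$. So we have a system for every $j_0$. Averaging over $j_0$, Theorem \ref{count} holds with $\lambda_s$ replaced by a uniform shift $j/Q$.

Let $Q\mid q$. Substituting $a\mapsto a-jq/Q$ gives
$$\E_a\,\E_{j\bmod Q}\,\mathbf 1\{(a+jq/Q,q)=1\}\,\Psi\Big(\frac aq+\frac jQ\Big)=\E_a\Psi(a/q)\prod_{p\mid Q,\ p\nmid q/Q}\Big(1-\frac1p\Big).$$
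The product is at least $1/L$. The indicator depends only on $j$ and on $a,q$ modulo $Q^2$. As before, each class modulo $Q^2$ contains fewer than $Q^2e^{7T}$ exceptional multiples of $Q$ of each sign. Summing over classes and over $Q$, we find $O(N^{4\beta}e^{7T})$ exceptional $q$ with a divisor in $[q^\alpha,q^\beta]$.

In this case $r$ and $\ell$ are bounded. So \eqref{par} holds for all large $M$, and $L\sigma$ is at most a fixed negative power of $N$.

\subsection{The main term}
We treat both cases together, and use two models. Put
$$\delta_1=\theta^{2m},\qquad\varepsilon=\delta_1^8,\qquad\delta_2=\varepsilon^9,\qquad\cI=[N,(1+\varepsilon)N].$$
Call $q\in\cI$ \emph{good} if it is exceptional for neither $\delta_1$ nor $\delta_2$. By Proposition \ref{model}, a good $q$ satisfies
\begin{equation}\label{good}
R_M(q)/\varphi(q)=\rho_{\delta_1}(q)+O(L\sigma)=\rho_{\delta_2}(q)+O(L\sigma).
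\end{equation}

By the counts above, every subinterval of $\cI$ of length $\delta_2^8N\ge N^{1-\kappa}$ contains a good integer. (In the additive case, look among the multiples of a fixed integer in $[(2N)^\alpha,N^\beta]$.) The Lipschitz bounds then give $\rho_{\delta_2}=\rho_{\delta_1}+O(L\sigma)$ throughout $\cI$. They also show that $\rho_{\delta_1}$ varies by $O(\delta_1)$ on $\cI$. So both functions are within $O(L\sigma)$ of one constant $\rho$.

Propositions \ref{model} and \ref{average} with $\delta=\delta_2$, followed by \eqref{CV}, give
$$\rho=\frac{\sum_{q\in\cI}R_M(q)}{\sum_{q\in\cI}\varphi(q)}+O(L\sigma)=c_MN^{2w_M-2}+O(L\sigma).$$
By \eqref{good}, every good $q$ therefore satisfies
\begin{equation}\label{final}
R_M(q)=\varphi(q)\big(c_Mq^{2w_M-2}+O(L\sigma)\big).
\end{equation}
For large $M$ we have $q^{2w_M-2}\ge e^{-2L/M}$. Since $\varepsilon\ge N^{-\kappa}$, the large integers up to $Y$ are covered by $O(Y^\kappa)$ intervals $\cI$.

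In the additive case the error in \eqref{final} is smaller than the main term by a power of $N$, once $M\ge M_0(\alpha,\beta)$. The number of exceptions up to $Y$ is $O(Y^{4\beta+15\kappa})$. This proves Theorem \ref{B}.

In the multiplicative case $\log(1/(L\sigma))\gg L/(L_2L_3^2)$. So \eqref{final} is an asymptotic formula for $M\ge CL_2L_3^2$, and $c_M\to1$ in this range. Let $\mathcal X$ consist of the $q$ that fail to be good for some such $M\le L^2$. Then $|\mathcal X\cap[1,Y]|\ll Y^{26\kappa}\le Y^\epsilon$. For $M>L^2$ the main term is $(1+o(1))\varphi(q)$, and the result follows from $R_{\lfloor L^2\rfloor}(q)\le R_M(q)\le\varphi(q)$. This proves Theorem \ref{A}.\qed

\end{document}
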